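# Polynomial-Time Estimation of Mixtures of Unimodal Elliptical Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** An algorithm is given that estimates any mixture of a fixed number of unimodal elliptical distributions in polynomial time. Each component has its own unknown centre, scale matrix and nonparametric density generator. No separation, moment condition or starting value is needed. The cost is polynomial in the dimension, the inverse total variation error and the logarithm of the range of scales. In particular, mixtures of multivariate power exponential distributions can be fitted within that family, from heavy tails to the uniform limit. When no two components have nearly the same centre and shape, the components and the Bayes classification rule are also recovered. The proof rests on a differential operator that removes all components but one, whatever their generators.

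## 1 Introduction

Model-based clustering treats each group in a population as one component of a finite mixture. Gaussian components are the traditional choice (Banfield and Raftery, 1993), but their fixed tail weight often misrepresents the groups. Alternatives include the multivariate $t$ distribution (Peel and McLachlan, 2000) and the multivariate power exponential (MPE) distribution (Gómez et al., 1998; Zhang and Liang, 2010). Dang, Browne and McNicholas (2015) developed a family of MPE mixtures, with a generalized expectation-maximization (GEM) algorithm, that covers tails both heavier and lighter than Gaussian. More recent work leaves the generator unspecified, while assuming that the components share both the generator and the scale matrix (Teng et al., 2026; Feng and Zhuang, 2026).

A basic question is whether such mixtures can be fitted correctly in polynomial time. The standard parametric families are identifiable (Holzmann et al., 2006), and constrained maximum likelihood is consistent (Coretto and Hennig, 2025). However, a GEM algorithm guarantees only that the likelihood does not decrease. For a fixed number of Gaussian components, the question was settled by Moitra and Valiant (2010) and Belkin and Sinha (2010), and with contamination by Liu and Moitra (2021) and Bakshi et al. (2022). Beyond the Gaussian case, the available guarantees require well-separated components (Kannan et al., 2008; Bakshi and Kothari, 2020), a polynomial family in fixed dimension (Belkin and Sinha, 2010), or translates of one known distribution (Kalavasis et al., 2026).

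Herein, the question is answered for the whole class of unimodal elliptical distributions. To our knowledge, the result is new even for MPE components. The Gaussian arguments use known relations between moments, whereas here the generators are arbitrary and moments need not exist. We use only the symmetry of each component and the monotonicity of its generator.

Several ideas are borrowed. Random projections and the search for a gap between scales come from Kalai et al. (2010) and Moitra and Valiant (2010). Liu and Moitra (2021) isolate Gaussian components by applying differential operators to generating functions. Our operators are built instead from rotations, and are analysed through the frequency decomposition familiar from representation theory. Iterative refinement of a small cover was used for mixtures of regressions by Diakonikolas and Kane (2020).

Section 2 describes the model and Section 3 the algorithm. The theorems are stated in Section 4 and discussed in Section 5. All proofs are in the appendices.

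## 2 Unimodal Elliptical Distributions

A random vector $X\in\mathbb R^p$ is *unimodal elliptical* if its density is
$$
f(x)=\det(\Sigma)^{-1/2}\,k\{(x-\mu)^\top\Sigma^{-1}(x-\mu)\},
$$
where $\Sigma$ is positive definite and the generator $k$ is nonincreasing. Table 1 gives examples.

**Table 1.** Some generators, up to normalization.

| Family | $k(s)$ |
|---|---|
| MPE, $0<\beta<\infty$ (Gaussian if $\beta=1$) | $\exp(-s^\beta/2)$ |
| Uniform on an ellipsoid (MPE with $\beta=\infty$) | $1\{s\le1\}$ |
| Multivariate $t$, any $\nu>0$ | $(1+s/\nu)^{-(\nu+p)/2}$ |
| Gaussian scale mixture | $\int r^{-p}e^{-s/(2r^2)}\,dF(r)$ |

Let $\mathbb B_p$ be the unit ball and $E(\mu,S)=\mu+S^{1/2}\mathbb B_p$. Write $\mathcal U_E$ for the uniform distribution on an ellipsoid $E$, and $tE$ for the dilation of $E$ about its centre. The sets $E(\mu,r^2\Sigma)$, $r>0$, are the *level ellipsoids* of $f$. Expressing $k$ as a mixture of indicator functions gives
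$$
X=\mu+R\,\Sigma^{1/2}U,
$$
where $U$ is uniform on $\mathbb B_p$ and $R>0$ is independent of $U$.

We consider mixtures $P=\sum_{g=1}^G\pi_gP_g$ of such distributions, with component densities $f_g$. An observation arises by drawing a label $g$, then the *latent ellipsoid* $\mathcal E=E(\mu_g,R_g^2\Sigma_g)$, and then a uniform point of $\mathcal E$. We use three definitions.

- $P$ has *range $L$ at tolerance $\varepsilon$* if, with probability at least $1-\varepsilon/100$, $\mathcal E$ lies in $2^L\mathbb B_p$ and has all semi-axes at least $2^{-L}$.
- A level ellipsoid $E$ of component $g$ is *$w$-heavy* if $\pi_gP_g\ge w\,\mathcal U_E$ as measures.
- $E'$ is *$\eta$-close* to $E$ if $(1-\eta)E\subset E'\subset(1+\eta)E$.

Every mixture has a finite range at every tolerance. The number $L$ plays the role of a bit length, and condition numbers exponential in $L$ are allowed.

For $E=E(\mu,S)$, put $\sigma(v)=(v^\top Sv)^{1/2}$. Comparing support functions shows that $E'$ is $\eta$-close to $E$ exactly when
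$$
|(\mu'-\mu)^\top v|+|\sigma'(v)-\sigma(v)|\le\eta\,\sigma(v)\quad\text{for all }v. \tag{1}
$$
Thus closeness survives a common dilation by $t\ge1$. Also, if one ellipsoid is $\eta$-close to both $E$ and $E'$, with $\eta\le1/3$, then $E'$ is $3\eta$-close to $E$. Comparing volumes shows that $\eta$-closeness implies $d_{\rm TV}(\mathcal U_E,\mathcal U_{E'})\le2p\eta$. Lastly, under $\mathcal U_E$,
$$
v^\top X\text{ has a symmetric unimodal density bounded by }\sqrt p/\sigma(v). \tag{2}
$$

## 3 Inference

Each component is invariant under the rotations of its own level ellipsoids. From the generators of these rotations we construct weight functions of six random linear combinations of the variables. Under these weights, all components other than a chosen one have zero moments of order at most two. A weighted regression then gives the centre and shape of the chosen component in all $p$ coordinates. The weights depend on a number of unknown parameters bounded in terms of $G$, so those parameters can be enumerated.

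This step has only additive accuracy. Relative accuracy in every direction is obtained by repeating it in a sequence of shrinking ellipsoids, called *windows*. The pseudo-code is:

1. Start with the window $2^L\mathbb B_p$.
2. For each window, map it to the unit ball and compute candidate ellipsoids (Appendix B). Record all of them.
3. Among the candidates whose volume is small enough, select a few by greedy covering. Use them as the new windows, and return to Step 2 a polynomial number of times (Appendix C).
4. For each $G$-tuple of recorded ellipsoids, fit the generators and mixing weights. Select one fit by minimum distance (Appendix D).

## 4 Results

Cost counts both observations and operations on real numbers. Evaluating elementary functions or the gamma function, and generating uniform, Gaussian or gamma variates, count as single operations. Throughout, $L\ge1$ and $0<\varepsilon<1/2$. The positive constants $c$ and $C$ depend only on $G$ and may change from line to line.

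### 4.1 Density estimation

**Theorem 1.** *Fix $G$. There is an algorithm with cost $(pL/\varepsilon)^C$ and the following property. Given $p$, $L$, $\varepsilon$ and independent observations from any mixture $P$ of at most $G$ unimodal elliptical distributions with range $L$ at tolerance $\varepsilon$, it returns a mixture $\hat P$ of at most $G$ unimodal elliptical distributions. With probability at least $0.9$,*
$$d_{\rm TV}(P,\hat P)\le\varepsilon.$$

There is no lower bound on the mixing weights, and components may overlap or coincide. For MPE data, the estimate can be kept within the family.

**Theorem 2.** *Fix $G$. Suppose that $P$ is a mixture of $G$ MPE distributions with $|\mu_g|\le2^L$, all eigenvalues of $\Sigma_g$ in $[2^{-L},2^L]$, and $\beta_g\in[1/L,\infty]$. At cost $(pL/\varepsilon)^C$, one can compute a mixture $\hat P$ of $G$ MPE distributions such that $d_{\rm TV}(P,\hat P)\le\varepsilon$ with probability at least $0.9$.*

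### 4.2 Clustering

Two components with the same level ellipsoids merge into one unimodal elliptical distribution, so recovering labels requires some condition. Call the components *$\gamma$-distinct* if each component $g$ has a level ellipsoid $E_g^*$ such that:

- given the label $g$, $\mathcal E\subset E_g^*$ with probability at least $1-\varepsilon/100$; and
- no level ellipsoid of another component is $\gamma$-close to $E_g^*$.

For small $\gamma$, this allows almost complete overlap.

**Theorem 3.** *Let $p\ge2$ and $0<\gamma<1/2$. Suppose that $P$ has $G$ components, which are $\gamma$-distinct and have weights $\pi_g\ge\varepsilon$, and that $P$ has range $L$ at tolerance $\varepsilon$. Put $\varepsilon_0=\{\varepsilon\gamma/(pL)\}^C$. Every mixture $\hat P$ of at most $G$ unimodal elliptical distributions with $d_{\rm TV}(P,\hat P)\le\varepsilon_0$ satisfies, after relabelling,*
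$$
\sum_{g=1}^G\|\pi_gf_g-\hat\pi_g\hat f_g\|_1\le\varepsilon .
$$
*The rule $x\mapsto\arg\max_g\hat\pi_g\hat f_g(x)$ then has misclassification probability within $\varepsilon$ of the Bayes error.*

Hence, if the range bound also holds at tolerance $\varepsilon_0$, running the algorithm of Theorem 1 at that accuracy gives such a rule at cost polynomial in $p$, $L$, $1/\varepsilon$ and $1/\gamma$. The same holds for the algorithm of Theorem 2 under its hypotheses.

## 5 Discussion

Polynomial-time estimation of a fixed number of overlapping components was shown to follow from elliptical symmetry and unimodality. The tail weight and peakedness of a component need not be known, or even described by finitely many parameters.

Two features of the cost cannot simply be removed. Some dependence on $L$ is present already for one decreasing density (Birgé, 1987). The exponent must grow with $G$ for statistical query algorithms, even with Gaussian components (Diakonikolas et al., 2017).

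The exponent obtained here grows very rapidly with $G$, and the algorithm is not proposed as a practical replacement for GEM. It does not compute the maximum likelihood estimate or impose parsimonious scale structures. Natural next problems are an exponent linear in $G$, tolerance to a fixed fraction of arbitrary outliers, and skewed components.

# Appendix

We use one standard inequality (Carbery and Wright, 2001). If $q$ is a nonzero real polynomial of degree at most four in independent standard Gaussian variables, then
$$
\Pr\{|q|\le t\,(\mathbb Eq^2)^{1/2}\}\le Ct^{1/4}. \tag{3}
$$
Matrix norms are operator norms, except for the Frobenius norm $\|\cdot\|_F$.

## A Isolating one component

### A.1 The operator

Let $n\ge2$. For $y\in\mathbb R^n$, put
$$
s=|y|^2,\qquad \zeta=e_1+\mathrm ie_2,\qquad z=\zeta^\top y,\qquad \Omega=e_2e_1^\top-e_1e_2^\top .
$$
Consider pairs $(\nu_j,\Lambda_j)$, $j=1,\dots,J$, with $\nu_j\in\mathbb R^n$ and $\Lambda_j$ positive definite. Define
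$$
(d_j,\alpha_j)=\begin{cases}\big(1,\ \tfrac{\mathrm i}2\,\overline{\zeta^\top\Lambda_j\zeta}\big),&\Lambda_j\ne I,\\[2pt] \big(0,\ \mathrm i\,\overline{\zeta^\top\nu_j}\big),&\Lambda_j=I,\end{cases}
$$
and assume that every $\alpha_j\neq0$. Let $\omega_j^2$ be the determinant of the leading $2\times2$ block of $\Lambda_j$, and let $N_j=(5^j-1)/2$. Set
$$
V_j=\{\Lambda_j\Omega(y-\nu_j)\}\cdot\nabla,\qquad Q_j(x)=x\prod_{a=1}^{N_j}(x^2+a^2\omega_j^2),\qquad \mathcal D=Q_J(V_J)\cdots Q_1(V_1).
$$
Each $V_j$ is divergence-free, so the transpose of $\mathcal D$ is $\mathcal D^*=Q_1(-V_1)\cdots Q_J(-V_J)$. Put
$$
m=\sum_j5^j,\qquad T=m+\sum_jd_j5^j,\qquad \alpha=\prod_j\alpha_j^{5^j},\qquad c_{n,a}=\frac{\pi^{n/2}\,a!}{\Gamma(a+n/2)}.
$$
For $\chi\in C_c^{m+1}(0,\infty)$ and $l\in\{0,1\}$, define
$$
H_l=\frac{(-1)^m\operatorname{vol}(\mathbb B_n)}{\alpha\,c_{n,T+l}}\;\mathcal D^*\big\{\bar z^{\,T+l}s^{1-n/2-T-l}\chi(s)\big\}. \tag{4}
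$$

**Lemma 1.**

*(i) Let $X\in\mathbb R^p$ be elliptical with centre $\mu_j$ and scale matrix $\Sigma_j$. Let $Y=BX-b$, where $B\mu_j-b=\nu_j$ and $B\Sigma_jB^\top=\Lambda_j$. Let $q$ be a polynomial of degree at most two with $\mathbb E[|q(X)|;|Y|\le r]<\infty$ for all $r$. Then $\mathbb E[q(X)H_l(Y)]=0$.*

*(ii) For every locally integrable $k$ on $(0,\infty)$,*
$$
\frac1{\operatorname{vol}(\mathbb B_n)}\int z^l\,k(|y|^2)H_l(y)\,dy=\int k(s)\chi^{(m)}(s)\,ds .
$$
*Moreover, $H_1$ integrates to zero against $k(|y|^2)$ times any of $1,\bar z,y_3,\dots,y_n$.*

*Proof.* (i) The flow of $V_j$ is $\Phi_t(y)=\nu_j+e^{t\Lambda_j\Omega}(y-\nu_j)$. The matrix $\Lambda_j\Omega$ has rank two and nonzero eigenvalues $\pm\mathrm i\omega_j$. Hence the coefficients of $\Phi_t$ are trigonometric polynomials of degree one in $\omega_jt$.

Say that a distribution $\xi$ on $\mathbb R^n$ has *degree at most $N$* if, for every test function $\varphi$, the function $t\mapsto\xi(\varphi\circ\Phi_t)$ is a trigonometric polynomial of degree at most $N$ in $\omega_jt$. Since $V_j$ acts on this function as $-d/dt$, the operator $Q_j(V_j)$ annihilates distributions of degree at most $N_j$.

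Let $V=v(y)\cdot\nabla$ be any divergence-free affine vector field. Then $V(\varphi\circ\Phi_t)=(V_t\varphi)\circ\Phi_t$, where $V_t$ has coefficient vector $e^{t\Lambda_j\Omega}v(\Phi_{-t}y)$. This is trigonometric of degree at most two. Therefore, applying $V$ raises the degree by at most two.

Now take $\xi(\varphi)=\mathbb E[q(X)\varphi(Y)]$. The flow
$$
x\mapsto\mu_j+\exp(t\Sigma_jB^\top\Omega B)(x-\mu_j)
$$
preserves the distribution of $X$ and projects to $\Phi_t$. Its coefficients are also trigonometric of degree one in $\omega_jt$. Hence $\xi$ has degree at most two. After the first $j-1$ factors of $\mathcal D$ are applied, the degree is at most $2+2\sum_{a<j}5^a=N_j$. The next factor gives zero, so $\mathcal D\xi=0$. Since $\xi$ is a locally finite measure, this identity extends to test functions in $C_c^m$.

(ii) Say that a function has *type $a$* if the rotation $z\mapsto e^{\mathrm it}z$ multiplies it by $e^{\mathrm iat}$. Multiplication by $z$ and the operator $\partial_{\bar z}$ raise the type by one. Their conjugates lower it by one, and $\partial_{y_3},\dots,\partial_{y_n}$ preserve it. With $z_j=\zeta^\top\nu_j$,
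$$
\Lambda_j\Omega(y-\nu_j)=\frac{\Lambda_j\zeta\,(\bar z-\bar z_j)-\Lambda_j\bar\zeta\,(z-z_j)}{2\mathrm i}.
$$
If $\Lambda_j\ne I$, the part of $V_j$ that raises the type most is therefore $\alpha_jz\partial_{\bar z}$. If $\Lambda_j=I$, then $V_j=\mathrm i(z-z_j)\partial_z-\mathrm i(\bar z-\bar z_j)\partial_{\bar z}$, and that part is $\alpha_j\partial_{\bar z}$.

These parts commute, and $Q_j$ is monic of degree $5^j$. Hence
$$
\mathcal D=\alpha z^{T-m}\partial_{\bar z}^m+\text{terms that raise the type by less than }T.
$$
For smooth $k$, the part of $\mathcal D\{z^lk(s)\}$ of type $T+l$ is thus $\alpha z^{T+l}k^{(m)}(s)$. Only this part contributes when paired with the function in braces in (4). The first claim follows from
$$
\int_{\mathbb R^n}|z|^{2a}F(|y|^2)\,dy=c_{n,a}\int_0^\infty s^{a+n/2-1}F(s)\,ds
$$
and $m$ integrations by parts. The functions in the second claim have type below one, so their images under $\mathcal D$ have no part of type $T+1$. General $k$ follows by approximation in $L^1_{\rm loc}$. ∎

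We always choose $\chi$ as follows. Let $\psi$ be a fixed $C^1$, piecewise polynomial probability density, rescaled to an interval $[s_0,s_1]\subset(0,1]$. For $t\ge1$, let $\chi$ be the convolution of $\psi$ with $m$ copies of $1_{[0,t]}$. Then
$$
\chi^{(m)}(s)=\sum_{a=0}^m(-1)^a\binom ma\psi(s-at). \tag{5}
$$

### A.2 Rounding the components

Lemma 1 is exact, but components may nearly coincide or be very distant. Let $0<u\le\min(c,1/p)$ and $2\le n\le p$. Fix an ellipsoid $E(\mu,S)\subset\mathbb B_p$ and an $n\times p$ matrix $B$ with $BSB^\top=I$. For each of at most $2G$ components, put
$$
\nu_g=B(\mu_g-\mu),\qquad\Lambda_g=B\Sigma_gB^\top .
$$
Rescale $\Sigma_g$, and correspondingly $R_g$, so that $\operatorname{tr}\Lambda_g=n$. Assume that
$$
\|B\|\le u^{-C},\qquad|\mu_g-\mu|\le u^{-C}|\nu_g|,\qquad\|\Sigma_g-S\|\le u^{-C}\|\Lambda_g-I\|, \tag{6}
$$
and that $s_0^{-n}$, $(s_1-s_0)^{-1}$ and $t$ are at most $u^{-C}$.

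Let $C_1\ge2$ be an integer, to be chosen later in terms of $G$. There are at most $6G$ numbers of the form $\|\Lambda_g-I\|$, $|\nu_g|$ or $1/|\nu_g|$. Hence, for some $\theta=u^{C_1^a}$ with $0\le a\le6G$, none of them lies in $(\theta_*,\theta]$, where $\theta_*=\theta^{C_1}$. Each component is then of one of four kinds.

| Kind | Condition |
|---|---|
| Remote | $\lvert\nu_g\rvert\ge1/\theta_*$ |
| Coincident | $\lVert\Lambda_g-I\rVert\le\theta_*$ and $\lvert\nu_g\rvert\le\theta_*$ |
| Shifted | $\lVert\Lambda_g-I\rVert\le\theta_*$ and $\theta<\lvert\nu_g\rvert<1/\theta$ |
| Reshaped | $\lVert\Lambda_g-I\rVert>\theta$ and $\lvert\nu_g\rvert<1/\theta$ |

Form $P^\circ$ from $P$ as follows. Delete the remote components. Replace $\Sigma_g$ by $S$ in the shifted and coincident components, and $\mu_g$ by $\mu$ in the coincident ones. Keep the weights and the distributions of the $R_g$.

Below, $K$ denotes a quantity at most $\theta^{-C}$, where **$C$ does not depend on $C_1$**.

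**Lemma 2.**

*(i) After multiplying $B$ on the left by a suitable orthogonal matrix, the functions $H_l$ built from the shifted and reshaped components of $P^\circ$ are supported in $K\mathbb B_n$. Their supremum norms and Lipschitz constants are at most $K$. If $n=6$, this holds simultaneously for the constructions in the planes $(y_1,y_2)$, $(y_3,y_4)$ and $(y_5,y_6)$.*

*(ii) If $F$ is supported in $D\mathbb B_p$, $D\ge1$, and has supremum norm and Lipschitz constant at most one, then*
$$\Big|\int F\,dP-\int F\,dP^\circ\Big|\le KD\theta_*^{1/4}.$$

*Proof.* (i) Choose the orthogonal matrix uniformly at random. The two directions of any one plane are then distributed as the Gram–Schmidt orthonormalization $o_1,o_2$ of standard Gaussian vectors $a_1,a_2$. For the traceless matrix $\Delta=\Lambda_g-I$, put
$$
q=|a_1|^2\,a_1^\top\Delta a_2-(a_1^\top a_2)\,a_1^\top\Delta a_1 .
$$
Then $|o_1^\top\Delta o_2|\ge|q|/(|a_1|^3|a_2|)$ and $\mathbb Eq^2=n(n+4)\|\Delta\|_F^2$. By (3) and a union bound, with positive probability,
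$$
|\zeta^\top\Lambda_g\zeta|\ge c\|\Lambda_g-I\|/n,\qquad|\zeta^\top\nu_g|\ge c|\nu_g|/n
$$
for all components and all the required planes.

Thus every $|\alpha_j|\ge1/K$. The coefficients of each $V_j$ are at most $K$, and $m,T\le C$. Also, $\operatorname{vol}(\mathbb B_n)/c_{n,T+l}\le K$. The bounds now follow from (4).

(ii) By symmetry and unimodality in the direction of $\mu_g$, we have $P_g(D\mathbb B_p)\le\min(1,2D/|\mu_g|)$. For a remote component, this is at most $KD\theta_*$.

Couple a shifted or coincident component with its replacement, using the same $R_g$ and $U$. By (6),
$$
\|\Sigma_g^{1/2}-S^{1/2}\|\le\|\Sigma_g-S\|^{1/2}\le K\theta_*^{1/2}.
$$
If $R_g\le\theta_*^{-1/4}$, the two points are within $K\theta_*^{1/4}$ of each other. Otherwise, since $\|\Sigma_g\|$ and $\|S\|$ are at least $\|B\|^{-2}$, the bound (2) shows that each point lies in $D\mathbb B_p$ with conditional probability at most $KD\theta_*^{1/4}$. ∎

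## B Estimation in one window

**Proposition 1.** *Let $0<u\le\min(c,1/p)$. At cost $u^{-C}$, one can compute a list of pairs $(\hat\mu,\hat S)$ with the following property. For each fixed $u$-heavy level ellipsoid $E=E(\mu,S)\subset\mathbb B_p$, with probability at least $1/2$ some pair satisfies $|\hat\mu-\mu|\le u$ and $\|\hat S-S\|\le u$.*

The proof has two cases, and the algorithm returns the union of their lists. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $S$.

### B.1 Nearly flat ellipsoids

Suppose that $p\le6$ or $\lambda_7\le u^{12}$. Put $r=\min(p,6)$, and let $v_1,\dots,v_r$ be the longest semi-axis vectors of $E$. Since $P\ge u\,\mathcal U_E$, a batch of $r+1$ observations is a sample from $\mathcal U_E$ on an event of probability at least $u^7$. On that event,
$$
x_j=\mu+\sum_{a\le r}U_{ja}v_a+\xi_j,\qquad|\xi_j|\le u^6,\qquad j=0,\dots,r,
$$
where the $U_j$ are independent and uniform on $\mathbb B_p$.

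By (2), each vector $(U_{j1},\dots,U_{jr})$ with $j\ge1$ is at distance at least $1/(24\sqrt p)$ from the affine hull of its predecessors, with conditional probability at least $11/12$. Thus, with probability at least $1/2$, the matrix with rows $(1,U_{j1},\dots,U_{jr})$ has an inverse of norm at most $Cp^3$.

Each of $\mu,v_1,\dots,v_r$ is then within $Cu^3$ of a linear combination of the $x_j$ with coefficients at most $Cp^3$. Enumerate these coefficients on a grid of mesh $u^3$, and output $\hat\mu$ together with $\hat S=\sum_a\hat v_a\hat v_a^\top$. Repeating with $\lceil u^{-8}\rceil$ batches proves this case.

### B.2 The remaining ellipsoids

Suppose that $p\ge7$ and $\lambda_7>u^{12}$.

**A random projection.** Draw a $6\times p$ standard Gaussian matrix $A$, with rows $a_1^\top,\dots,a_6^\top$. Let $\Sigma_g^\perp$ be the part of $\Sigma_g$ that is Frobenius-orthogonal to $S$, and put
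$$
q_g=(a_1^\top\Sigma_ga_2)(a_3^\top Sa_4)-(a_1^\top Sa_2)(a_3^\top\Sigma_ga_4).
$$
With probability at least $3/4$, the following hold for all $g$:

(a) $\|A\|\le C\sqrt p$ and $ASA^\top\succeq cu^{12}I$;

(b) $\mathbb E(|X|/|AX|)^4\le C$, both for $X\sim P$ and for $X=S^{1/2}U$;

(c) $|A(\mu_g-\mu)|\ge c|\mu_g-\mu|$;

(d) $|q_g|\ge c\|\Sigma_g^\perp\|_F\|S\|_F$.

For (a), note that $ASA^\top$ dominates $\lambda_6$ times a $6\times6$ Wishart matrix with six degrees of freedom. For (b), every $x\ne0$ satisfies $\mathbb E_A(|x|/|Ax|)^4=1/8$, so Markov's inequality applies. Part (c) is immediate. Part (d) follows from (3), because $\mathbb Eq_g^2=2\|\Sigma_g^\perp\|_F^2\|S\|_F^2$.

Fix such an $A$. Let $B=WA$, where $W$ is chosen so that $BSB^\top=I$. The first two bounds in (6) follow from (a) and (c). For the third, $q_g$ is unchanged when $\Sigma_g$ is replaced by $\Sigma_g-S$, and
$$
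A(\Sigma_g-S)A^\top=W^{-1}(\Lambda_g-I)W^{-\top}.
$$
Hence (d) gives $\|\Sigma_g^\perp\|_F\le u^{-C}\|\Lambda_g-I\|$. Writing $\Sigma_g=\lambda S+\Sigma_g^\perp$ and using $\operatorname{tr}\Lambda_g=6$ gives $|\lambda-1|\le u^{-C}\|\Sigma_g^\perp\|_F$. This proves (6).

Apply Appendix A.2 with $n=6$, $[s_0,s_1]=[1/(2p),1/p]$ and $t=2^{m+1}/u$, absorbing the orthogonal matrix into $W$. Put $Y=B(X-\mu)$. Under both $P$ and $P^\circ$,
$$
\mathbb E[1+|X|^4;\ |Y|\le r]\le K(1+r)^4 . \tag{7}
$$
Indeed, $|Y|\le r$ implies $|AX|\le K(1+r)$, so (b) applies under $P$. For a modified component, subtract its centre, which has norm at most $K$, and use the second part of (b).

**Exact identities.** Put
$$
M=SB^\top,\qquad Z=X-\mu-MY,\qquad S_\perp=S-MM^\top\ne0 .
$$
The coincident components of $P^\circ$ sum to a measure $P_0=\int\mathcal U_{rE}\,d\Pi(r)$. It has mass at most one and satisfies $P_0\ge u\,\mathcal U_E$.

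Under $\mathcal U_{rE}$, given $Y$, the vector $Z$ is a linear image of a uniform point in a $(p-6)$-dimensional ball. Its conditional mean is zero and its conditional covariance is $(r^2-|Y|^2)S_\perp/(p-4)$.

Relative to $dy/\operatorname{vol}(\mathbb B_6)$, the images under $Y$ of the measures $P_0$, $ZP_0$ and $ZZ^\top P_0$ therefore have densities $k_1(|y|^2)$, $0$ and $k_2(|y|^2)S_\perp$. Here
$$
k_1(s)=c_p\int r^{-6}\Big(1-\frac s{r^2}\Big)_+^{(p-6)/2}d\Pi(r),\qquad
k_2(s)=\frac{c_p}{p-4}\int r^{-4}\Big(1-\frac s{r^2}\Big)_+^{(p-4)/2}d\Pi(r),
$$
with $c_p=\operatorname{vol}(\mathbb B_6)\operatorname{vol}(\mathbb B_{p-6})/\operatorname{vol}(\mathbb B_p)\in[1,p^3]$.

Both functions are at most $c_ps^{-2}$ for $s\ge1$, and at most $K$ for $s\ge s_0$. Because $P_0\ge u\,\mathcal U_E$, both are at least $c_pu^2/2$ for $s\le1/p$. By (5), the numbers $\kappa_a=\int k_a\chi^{(m)}$, $a=1,2$, satisfy
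$$
K\ge\kappa_a\ge c_p\big(u^2/2-2^mt^{-2}\big)\ge u^2/4 .
$$
Lemma 1(i) removes the shifted and reshaped components. Since $y=(z\bar\zeta+\bar z\zeta)/2+(0,0,y_3,\dots,y_6)^\top$, Lemma 1(ii) then gives, under $P^\circ$,
$$
\begin{aligned}
\mathbb E[H_1(Y)X]&=\tfrac12\kappa_1M\bar\zeta,\\
\mathbb E[H_0(Y)(X-MY)]&=\kappa_1\mu,\\
\mathbb E[H_0(Y)ZZ^\top]&=\kappa_2S_\perp .
\end{aligned} \tag{8}
$$
The first identity, used in the three planes, determines all six columns of $M$. The second then determines $\mu$, and the third determines $S=S_\perp+MM^\top$.

Let $\tilde X=(1,X^\top)^\top$. We have expressed $(\mu,S)$ as a polynomial function of four matrices $\mathbb E[H(Y)\tilde X\tilde X^\top]$, together with $A$, $W$, $b=B\mu$, $1/\kappa_1$ and $1/\kappa_2$. This function has bounded degree and its arguments have size at most $K$. Small errors in the arguments are therefore magnified by at most $K$.

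**Returning to $P$.** Multiply each entry of $H(Y)\tilde X\tilde X^\top$ by a Lipschitz cutoff equal to one on $D\mathbb B_p$ and zero outside $2D\mathbb B_p$. By (7), this changes its expectation by at most $KD^{-2}$ under either measure. The truncated function has supremum norm and Lipschitz constant at most $KD^2$.

Taking $D=\theta_*^{-1/16}$ in Lemma 2(ii), the expectations under $P$ and $P^\circ$ differ by at most $K\theta_*^{1/16}$. Now fix $C_1$ large enough that using $P$ in (8) causes an error of at most $u/3$ in $(\mu,S)$. With this choice, $K\le u^{-C}$.

**Enumeration.** The construction depends on the bounded integers $J$ and $T$, and on
$$
W,\quad b,\quad(\nu_j,\Lambda_j)_{j\le J},\quad\text{the prefactors in (4)},\quad1/\kappa_1,\quad1/\kappa_2 .
$$
These comprise at most $C$ real numbers, each of size at most $u^{-C}$. Near their correct values, each function $H(WAx-b)$ is $K$-Lipschitz in these parameters, uniformly in $x$, and is supported where $|Ax|\le K$.

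Enumerate the parameters on a grid of mesh $u^C$. At every grid point, replace the expectations in (8) by sample means and output the resulting pair. By (7), the grid point nearest to the correct values adds an error of at most $u/3$. At that point, (7) also bounds the variance of every summand by $K$. By Chebyshev's inequality, $u^{-C}$ observations make the sampling error in $(\mu,S)$ at most $u/3$ with probability at least $3/4$. This proves Proposition 1. ∎

## C Refining the windows

**Proposition 2.** *Let $0<w,\eta<1/2$. At cost $\{pL/(w\eta)\}^C$, one can compute a list of ellipsoids with the following property. For each fixed $w$-heavy level ellipsoid $E\subset2^L\mathbb B_p$ with semi-axes at least $2^{-L-1}$, some member of the list is $\eta$-close to $E$ with probability at least $1-1/(100G)$.*

*Proof.* We may assume that $\eta\le1/(4p)$. Put
$$
\rho=w/16,\qquad\sigma_0=\rho/(16\sqrt p),\qquad\xi=\sigma_0\sqrt\eta .
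$$
At round $j=0,1,\dots$, we keep at most $8/w$ windows, each of volume at most $v_j=2^{-j}\operatorname{vol}(2^L\mathbb B_p)$. We maintain the following invariant: either an ellipsoid $\eta$-close to $E$ has been recorded, or some window $F$ has $\mathcal U_E(F)\ge\rho$. It holds initially.

**Shrinking.** The algorithm treats every window in the same way, so consider one with $\mathcal U_E(F)\ge\rho$. Use affine coordinates in which $F=\mathbb B_p$, and write $E=E(\mu,S)$. By (2), every semi-axis of $E$ is at most $2\sqrt p/\rho$. Hence $E\subset(5\sqrt p/\rho)\mathbb B_p$.

After rescaling, Proposition 1 gives a list containing a pair with
$$
|\hat\mu-\mu|\le\xi\eta/8,\qquad\|\hat S-S\|\le\xi^2\eta/8 .
$$
For every pair in the list with $\hat S+\xi^2I$ positive definite, record the candidate $\hat E=E(\hat\mu,\hat S+\xi^2I)$. For the good pair, (1) shows that $\hat E$ is $\eta/4$-close to $E^+=E(\mu,S+\xi^2I)$.

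If every semi-axis of $E$ is at least $\sigma_0$, then $E\subset E^+\subset(1+\eta/2)E$. In this case $\hat E$ is $\eta$-close to $E$.

Otherwise, $E^+$ lies in a slab of half-width $2\sigma_0$. The points $\mu+S^{1/2}U$ and $\mu+(S+\xi^2I)^{1/2}U$ differ by at most $\xi$, so $\mathcal U_{E^+}\{(1+\xi)F\}\ge\rho$. By (2), the slab contains at most a fraction $4\sigma_0\sqrt p$ of the ball $(1+\xi)F$. Therefore,
$$
\operatorname{vol}(\hat E)\le(1+\eta)^p(1+\xi)^p\,\frac{4\sigma_0\sqrt p}{\rho}\operatorname{vol}(F)\le\tfrac12\operatorname{vol}(F).
$$
Also, $\hat E\supset(1-\eta)E$, so $\mathcal U_E(\hat E)\ge3/4$.

**Pruning.** Draw a fresh sample and scan all candidates of volume at most $v_{j+1}$. Keep a candidate if its part outside those already kept contains at least a fraction $w/8$ of the sample. At most $8/w$ candidates are kept, and they become the new windows.

Consider all sets formed by removing at most $8/w$ candidates from another candidate. The logarithm of their number is polynomially bounded. By Hoeffding's inequality, a polynomial sample estimates all their probabilities to within $w/8$.

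At the end of the scan, the part of $\hat E$ outside the new windows therefore has $P$-probability at most $w/4$. Its $\mathcal U_E$-probability is at most $1/4$. The new windows together have $\mathcal U_E$-probability at least $1/2$, so one of them has probability at least $w/16=\rho$. This preserves the invariant.

**Termination.** A window with $\mathcal U_E(F)\ge\rho$ has volume at least $\rho\operatorname{vol}(E)$. This is impossible once $j>p(2L+1)+\log_2(1/\rho)$, so a close ellipsoid has been recorded by then. Use fresh observations in each round, and repeat each call to Proposition 1 logarithmically many times. The total failure probability is then at most $1/(100G)$. ∎

## D Model selection and performance assessment

### D.1 Proof of Theorem 1

Put $\eta=\varepsilon/(100p)$, $N=\lceil4L/\eta\rceil$ and $w=\varepsilon/(200GN)$. Round each $R_g$ down to an integer power of $1+\eta$. For each $g$, the latent ellipsoids satisfying the range condition round to level ellipsoids $E_{gi}$ indexed by at most $N$ consecutive powers.

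Retain those $E_{gi}$ that arise in this way with probability at least $2w$. Let $v_{gi}$ be $(1+\eta)^{-p}$ times that probability. With sums over retained indices,
$$
\pi_gP_g\ge\sum_iv_{gi}\,\mathcal U_{E_{gi}},\qquad v_{gi}\ge w,\qquad\sum_{g,i}v_{gi}\ge1-0.03\varepsilon . \tag{9}
$$
The range condition, the discarded indices and the rounding each lose at most $\varepsilon/100$.

For each component with a retained index, let $E_g$ be its smallest retained ellipsoid. By Proposition 2, with probability at least $0.99$ the list contains an ellipsoid $\hat E_g$ that is $\eta$-close to $E_g$, for all such $g$. Closeness survives dilation. Hence some mixture $P^*$ of the uniform distributions on
$$
(1+\eta)^i\hat E_g,\qquad0\le i<N,\quad1\le g\le G, \tag{10}
$$
satisfies $d_{\rm TV}(P,P^*)\le0.05\varepsilon$. Every mixture of this form has at most $G$ unimodal elliptical components.

For each $G$-tuple from the list, the ellipsoids (10) partition $\mathbb R^p$ into at most $(N+1)^G$ cells, on which all their uniform densities are constant. The $L^1$ distance between two such mixtures equals the $\ell_1$ distance between their cell probabilities.

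Estimate the cell probabilities of $P$ from data, and those of each uniform distribution by simulation, to $\ell_1$ error $\varepsilon/100$. Choose the mixing weights to minimize the estimated $\ell_1$ distance, to within $\varepsilon/100$, by subgradient descent on the simplex. For the correct tuple, the triangle inequality shows that the fit is within $0.2\varepsilon$ of $P$ in total variation.

It remains to select a fit. Given finitely many densities that can be evaluated and simulated, the minimum distance estimate selects one whose total variation error is at most three times the best error plus $\varepsilon/10$, with probability at least $0.99$. Its cost is polynomial in $1/\varepsilon$ and the number of densities (Devroye and Lugosi, 2001, Chapter 6). Applying it completes the proof. ∎

### D.2 Proof of Theorem 2

Put $b=1/\beta\in[0,L]$. Differentiating the MPE generator shows that
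$$
R=(2Z_b)^{b/2},\qquad Z_b\sim\operatorname{Gamma}(1+pb/2,\,1),
$$
including at $b=0$. The density of $Z_b$ is at most one, and its mean is at most $1+pL$. Hence $P$ has range $L'=CL\log(pL/\varepsilon)$ at tolerance $\varepsilon$.

Obtain $E_g=E(\mu_g,S_g)$ and $\hat E_g=E(\hat\mu_g,\hat S_g)$ as in D.1. Write $\Sigma_g=c_gS_g$, so that $|\log c_g|\le CL'$. Replace $(\mu_g,\Sigma_g)$ by $(\hat\mu_g,c_g\hat S_g)$, keeping $\pi_g$ and $\beta_g$. Components without a retained index may be replaced arbitrarily. Outside an event of probability $0.02\varepsilon$, the corresponding latent ellipsoids are $\eta$-close. This changes $P$ by at most $0.04\varepsilon$ in total variation.

The remaining parameters can be enumerated. Indeed,
$$
d_{\rm TV}(\mathcal U_{rE},\mathcal U_{r'E})\le p\,|\log(r/r')|.
$$
For $b<b'$, couple $Z_{b'}$ as $Z_b$ plus an independent gamma variable. The trigamma function is less than two on $[1,\infty)$, so $\mathbb E\log(Z_{b'}/Z_b)\le p(b'-b)$. Also, $\mathbb E|\log(2Z_b)|\le C\log(2+pL)$. It follows that an MPE distribution is Lipschitz in $b$ and $\log c_g$, in total variation, with constant $Cp^2L$.

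A polynomial grid for $(\pi_g,\log c_g,b_g)_{g\le G}$, combined with all $G$-tuples from the list, therefore contains an MPE mixture within $\varepsilon/10$ of $P$. Minimum distance selection finishes the proof. ∎

### D.3 Proof of Theorem 3

**Lemma 3.** *Let $p\ge2$ and $0<u\le\min(c,1/p)$. Let $P$ and $\hat P$ be mixtures of at most $G$ unimodal elliptical distributions with $d_{\rm TV}(P,\hat P)\le u^C$. Suppose that $E$ is a $w$-heavy level ellipsoid of a component of $P$, with $w>u$. Then there is a nonempty set $\mathcal N$ of components of $\hat P$, each having a level ellipsoid $u$-close to $E$, such that*
$$
\sum_{h\in\mathcal N}\hat\pi_h\hat f_h\ge\frac{w-u}{\operatorname{vol}(E)}\quad\text{on }(1-u)E .
$$

*Proof.* Use coordinates in which $E=\mathbb B_p$. Apply Appendix A.2 to the components of both mixtures together, with $n=p$, $B=I$, $[s_0,s_1]=[1-u,1]$ and $t=2^{m+3}/u$.

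Let $k(|y|^2)$ and $\hat k(|y|^2)$ be the densities of the coincident parts of $P^\circ$ and $\hat P^\circ$, relative to $dy/\operatorname{vol}(\mathbb B_p)$. By Lemmas 1 and 2,
$$
\Big|\int(k-\hat k)\chi^{(m)}\Big|\le K\big\{\theta_*^{1/4}+d_{\rm TV}(P,\hat P)\big\}\le u/2,
$$
on choosing first $C_1$ and then the exponent in the hypothesis large enough.

Both generators are nonincreasing, and the two measures have mass at most one. Hence $k(s),\hat k(s)\le s^{-p/2}\le1/s$ for $s\ge1$. The terms with $a\ge1$ in (5) thus contribute at most $u/8$ for each generator. Since $k\ge w$ on $[0,1)$,
$$
\hat k(1-u)\ge\int\hat k\psi\ge\int k\psi-u\ge w-u .
$$

Let $\mathcal N$ consist of the coincident components of $\hat P$. For $h\in\mathcal N$, the level ellipsoid $E(\nu_h,\Lambda_h)$ is $2\theta_*$-close to $E$. Moreover, $\det\Lambda_h\le1$ because $\operatorname{tr}\Lambda_h=p$. For $|y|\le1-u$,
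$$
|\Lambda_h^{-1/2}(y-\nu_h)|^2\le\frac{(1-u+\theta_*)^2}{1-\theta_*}\le1-u .
$$
Undoing the rounding and using monotonicity of each generator gives the claim. ∎

To prove Theorem 3, use (9), also discarding the $E_{gi}$ that are not contained in $E_g^*$. The total retained weight is at least $1-0.04\varepsilon$. Because $\pi_g\ge\varepsilon$, every component retains an index. Take $u=\min\{c,\ \gamma/3,\ \varepsilon w/(100p)\}$.

On a retained $E_{gi}$, we have
$$
\pi_gf_g\ge a_{gi}:=\sum_{i'\ge i}\frac{v_{gi'}}{\operatorname{vol}(E_{gi'})}.
$$
Lemma 3 gives a nonempty set $\mathcal N_{gi}$ of fitted components whose weighted densities sum to at least $(1-u/w)a_{gi}$ on $(1-u)E_{gi}$.

The sets $\mathcal N_g=\bigcup_i\mathcal N_{gi}$ are pairwise disjoint. Otherwise, one fitted component has level ellipsoids $F$ and $F'$ that are $u$-close to $E_{gi}$ and $E_{g'i'}$, respectively, with $g\ne g'$. By symmetry, suppose that $F=tF'$ with $t\ge1$. Then $tE_{g'i'}$ is $3u$-close to $E_{gi}$. Dilating further gives a level ellipsoid of component $g'$ that is $\gamma$-close to $E_g^*$, a contradiction.

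There are at most $G$ fitted components, so each $\mathcal N_g$ is a singleton, which we label $g$. At any point, use the smallest retained $(1-u)E_{gi}$ containing it, if there is one. This gives
$$
\min(\pi_gf_g,\ \hat\pi_g\hat f_g)\ge\Big(1-\frac uw\Big)\sum_iv_{gi}\frac{1_{(1-u)E_{gi}}}{\operatorname{vol}(E_{gi})}.
$$
Summed over $g$, the right side has integral at least $1-0.06\varepsilon$. Therefore $\sum_g\|\pi_gf_g-\hat\pi_g\hat f_g\|_1\le0.12\varepsilon$.

Lastly, let $g^*$ and $\hat g$ be the Bayes and fitted labels at a point. Then
$$
\pi_{g^*}f_{g^*}-\pi_{\hat g}f_{\hat g}\le\sum_g|\pi_gf_g-\hat\pi_g\hat f_g|
$$
at that point. Integration bounds the excess misclassification probability. ∎
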